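\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title{The moduli of Mattei are periods.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the moduli of Mattei of a germ of singular holomorphic foliation
in the complex plane are computed by the integrals of a single $1$-form, such
as $x\,dy$, along the closed and asymptotic cycles of the leaves. No genericity
is assumed: dicritical components, saddle-nodes and resonances are allowed.
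\end{abstract}
\maketitle

Two singularities of holomorphic foliations in the complex plane can have the
same reduction, the same local models and the same holonomy without being
analytically equivalent. J.-F. Mattei \cite{Ma} measured this phenomenon: the
equisingular unfoldings of a germ are all induced by a universal one, whose
finitely many parameters are the \emph{moduli of Mattei}. They come out of a
cohomology group, and it is a standing problem to say what they measure on the
foliation itself (see the introductions of \cite{Ge,CG}). Y. Genzmer \cite{Ge}
classified a family of dicritical foliations with one such modulus. He predicted
that this modulus is obtained by integrating a generator of the relative
cohomology along a vanishing asymptotic cycle. The purpose of this article is
to establish such a description for all foliations.

\bigskip

Let $\F$ be the germ of foliation in $(\C^2,0)$ given by a vector field
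$X=a\partial_x+b\partial_y$ with an isolated zero, or by $\omega=a\,dy-b\,dx$,
and let $\pi:(M,D)\to(\C^2,0)$ be its reduction. We say that $\F$ is
\emph{degenerate} if the linear part of $X$ is nilpotent, possibly zero. The
other germs have no moduli of Mattei.

A \emph{cycle} is either a loop in a leaf, or a path $\gamma$ in a leaf,
parametrized by $\mathbb{R}$, that tends to the origin at both ends. The
integrals of a $1$-form along the cycles are its \emph{periods}. An equality of
periods is always required for all the cycles in some neighborhood of the
origin. On a cycle of the second kind, called \emph{asymptotic}, it means that
the difference of the two integrals over $\gamma|_{[-r,r']}$ tends to $0$ when
$r,r'\to+\infty$. A \emph{Liouville form} is a germ of holomorphic $1$-form
$\lambda$ with $d\lambda(0)\neq0$, for instance $x\,dy$.

An \emph{isoholonomic equivalence} from $\F$ to $\G$ is a topological
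equivalence $\phi$ that lifts to a homeomorphism $(M,D)\to(M',D')$ of the
reductions, holomorphic near the singular points and transversely holomorphic
elsewhere (compare the excellent maps of \cite{MMS}). The members of an
equisingular unfolding are related in this way. We say that $\phi$ is
\emph{strict} if moreover
\begin{enumerate}
\item its restriction to $D$ is holomorphic;
\item for each dicritical component $E$, the derivatives of $\phi|_D$ across
$E$ at the corners extend to an isomorphism between the normal bundles of $E$
and $\phi(E)$.
\end{enumerate}
Strictness freezes the moduli that can be seen on $D$, such as the cross-ratios
of the singular points. Finally, $\F$ is \emph{elliptic} if it is not
dicritical, all the singular points of its reduction have a negative real ratio
of eigenvalues, and $g\mapsto g'(0)$ embeds the holonomy group of each component
of $D$ in the unit circle.

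\bigskip

The main result says that the moduli which cannot be seen on $D$ are periods.

\begin{thm}\label{thm:main}
Let $\F$ be degenerate and let $\phi$ be a strict equivalence from $\F$ to $\G$.
Suppose that two Liouville forms $\lambda$ and $\lambda'$ satisfy
\[
\int_{\phi\circ\gamma}\lambda'=\int_\gamma\lambda
\]
for every cycle $\gamma$ of $\F$. Then $\F$ and $\G$ are analytically
equivalent, by a biholomorphism that sends each leaf where $\phi$ does. If $\F$
is not elliptic, it can be chosen to send $d\lambda$ to $d\lambda'$.
\end{thm}

An analytic equivalence is itself a strict equivalence preserving periods, so
this is a complete criterion. The statement is global: $\G$ need not be close to
$\F$. We also determine which periods occur (Theorem \ref{thm:real}): up to a
scalar, they form an affine space. Strictness cannot be removed from Theorem
\ref{thm:main} (Proposition \ref{prop:four}). Locally, however, the periods
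recover all the moduli of Mattei, cross-ratios included.

\begin{thm}\label{thm:unf}
Let $\F$ be degenerate and let $(\F_\tau)_{\tau\in(\C^\delta,0)}$ be its
universal equisingular unfolding. The periods of $x\,dy$ on $\F_\tau$ determine
a point $P(\tau)$ of the Milnor algebra $\C\{x,y\}/(a,b)$, which vanishes if
they are the periods of a holomorphic $1$-form on $\F$. The map $P$ is a germ of
holomorphic embedding.
\end{thm}

Both results rest on the following description of the relative cohomology of an
arbitrary singularity.

\begin{thm}\label{thm:exact}
Let $\F$ be any germ of singular foliation and let $\eta$ be a germ of
holomorphic $1$-form whose periods vanish. Then $\eta=du+h\omega$ for some formal
series $u$ and $h$. If $\F$ is not elliptic, they can be chosen convergent.
\end{thm}

The exception is needed: on a linear irrational saddle no $1$-form has periods,
and small divisors can make $u$ diverge.

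\bigskip

Other complete invariants are known in several classes: coefficients of normal
forms for generic foliations reduced by one blowing-up \cite{ORV}, invariants
for foliations that are regular after one blowing-up \cite{CG}, and the sliding
invariants of \cite{Tr}, which use an auxiliary foliation, for non-dicritical
germs with non-rational indices. When $\omega=df$, Theorem \ref{thm:unf} is a
form of the infinitesimal Torelli theorem for Brieskorn lattices \cite{Sa}.
Theorem \ref{thm:exact} is stated in \cite{Ge} for absolutely dicritical
foliations of cusp type, and it is due to L. Teyssier \cite{T1} for
saddle-nodes. Relative cohomology has also been studied for resonant saddles
\cite{BL,T2}, for logarithmic forms \cite{BC,P1,LS}, and in \cite{GB,Li}. We
borrow three ideas: the Zariski decomposition of the canonical bundle of a
foliation \cite{Br}, the transport of holonomy across corners with a first
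integral \cite{P2}, and the affine structure that an area form induces on the
leaves \cite{We}.

\section{Vector fields along the exceptional divisor.}

\subsection{The reduction.}

By a reduction we mean a sequence of blowing-ups after which the singular points
are reduced, each component of $D$ is either invariant or everywhere transverse
to the foliation (\emph{dicritical}), and the dicritical components are pairwise
disjoint. We take the minimal one, with at least one blowing-up. A \emph{saddle}
is a singular point whose ratio of eigenvalues is real and negative.

All objects on $M$ are germs along $D$. We use finite coverings $(U_i)$ of $D$
whose overlaps contain neither singular points nor corners. Near a regular point
we use a flow box $(t,z)$: the plaques are $z=cst$, and $D$ is $\{z=0\}$
(invariant component), $\{t=0\}$ (dicritical component) or $\{tz=0\}$.

Recall that the intersection form of $D$ is negative definite, that
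$H^0(D,\OO_M)=\C\{x,y\}$, and that $H^1(D,\OO_M)=0$. Since $D$ is compact and
connected, a cocycle of functions vanishing on $D$ is the coboundary of functions
vanishing on $D$.

Let $\Theta$ be the invertible sheaf of vector fields tangent to the foliation
and to $D$. Near a dicritical component it is generated by $t\partial_t$, so its
degree on this component is $0$. If $E$ is invariant, let $\val(E)$ be the
number of zeros on $E$, with multiplicity, of the restrictions to $E$ of the
local generators of $\Theta$. Every corner is such a zero, and
\[
\deg\Theta|_E=2-\val(E).
\]
The index formula of \cite{CS} gives $\val(E)\geq1$. Every center of $\pi$ is a
singular point or lies on a dicritical component. By induction, it is a zero of
the lift of $X$, and $\pi^*X$ is a section of $\Theta$.

\subsection{An extension lemma.}

\begin{lem}\label{lem:ext}
Suppose that $\F$ is degenerate.
\begin{enumerate}
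\item Some invariant component $E$ satisfies $\val(E)\geq3$.
\item Let $\xi_i$ be meromorphic vector fields on the $U_i$, tangent to the
foliation, with poles only along $D$. If all the $\xi_i-\xi_j$ are sections of
$\Theta$, then so are the $\xi_i$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1 -} Blowing up a zero with nilpotent linear part produces only such
zeros. A generator of $\Theta$ has a non-zero eigenvalue at the singular points
and along the dicritical components. Hence the divisor $\Delta$ of the section
$\pi^*X$ is not zero. It is effective and supported on $D$, so $\Delta^2<0$, and
$\deg\Theta|_E=\Delta\cdot E<0$ for some $E$. This proves (1).

\textbf{Step 2 -} Let $E_1$ be a component with $\val(E_1)=1$. Its unique zero is
simple and has index $E_1^2\neq0$, so it is a singular point with two non-zero
eigenvalues. By (1) it is a corner, with an invariant component $E_2$, and
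$\val(E_2)\geq 2$. If $\val(E_2)=2$, the second zero of $E_2$ has index
$E_2^2-1/E_1^2$, which is not zero by negative definiteness, and we can go on. We
obtain a chain $E_1,\dots,E_r$, called a \emph{twig}, attached to an invariant
component with $\val\geq3$. Distinct twigs are disjoint.

No $E_j$ has self-intersection $-1$. Indeed, its contraction would give a regular
point on an invariant curve if $j=1$. If $j>1$, it would give a point of
multiplicity one with two transverse invariant curves, which is reduced because
its blowing-up is reduced and non-dicritical. Both contradict minimality.

Set $d_{r+1}=0$, $d_r=1$ and $d_{j-1}=-E_j^2\,d_j-d_{j+1}$, so that
$d_0>d_1>\dots>d_r$. Let $N$ be the sum over all the twigs of the
$\mathbb{Q}$-divisors $\sum_j(d_j/d_0)E_j$. Its coefficients are smaller than
$1$. We claim that
\begin{equation}\label{eq:nef}
N\cdot E\leq-\deg\Theta|_E\qquad\text{for every component }E.
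\end{equation}
On a twig this is an equality. Let $E$ be a component to which $k\geq1$ twigs are
attached. If $k=\val(E)$, then $D$ is the union of $E$ and of its twigs, all the
singular points are corners, and $\F$ has no separatrix, contrary to \cite{CS}.
Hence $N\cdot E\leq k/2\leq(\val(E)-1)/2\leq\val(E)-2$. On the remaining
components, $N\cdot E=0$ and $\deg\Theta|_E\leq0$.

\textbf{Step 3 -} Let $Y$ be the smallest effective divisor such that all the
$\xi_i$ are sections of $\Theta(Y)$. If $E$ is a component of $Y$, the $\xi_i$
glue in a non-zero section of $\Theta(Y)|_E$. By (\ref{eq:nef}),
$(Y-N)\cdot E\geq0$. Write $Y-N=Y_+-Y_-$ with $Y_\pm$ effective and without
common component. Then $Y_+$ has the same support as $Y$, and
$Y_+^2\geq Y_+\cdot Y_-\geq0$. Therefore $Y=0$.
\end{proof}

\section{Forms without periods.}

We call \emph{leafwise form} a collection $\theta=(\theta_i)$ of holomorphic
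$1$-forms on the $U_i$ that vanish in restriction to the components of $D$ and
agree in restriction to the leaves. It has periods, and the functions
$\theta_i(\pi^*X)$ glue in an element $\theta(X)$ of $\C\{x,y\}$. A holomorphic
$1$-form $\eta$ on $(\C^2,0)$ defines a leafwise form. Since $a$ and $b$ are
coprime, $\eta(X)=X(u)$ means that $\eta-du$ is a multiple of $\omega$. Thus
Theorem \ref{thm:exact} is a special case of the following result.

\begin{prop}\label{prop:exact}
If the periods of a leafwise form $\theta$ vanish, then $\theta(X)=X(u)$ for some
$u\in\C[[x,y]]$. If $\F$ is not elliptic, $u$ can be chosen convergent.
\end{prop}

\begin{proof}
We work above a ball in which the periods vanish. A point $q\notin D$ is
\emph{accessible} if it is the end of a path in its leaf that comes from the
origin. Two such paths, equal or not, form an asymptotic cycle. Hence the
integral of $\theta$ along such a path converges to a number $u(q)$ that depends
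only on $q$. The function $u$ is a primitive of $\theta$ along the leaves.

A point $p\in D$ is \emph{good} if it has a neighborhood in which all the points
outside some analytic curve are accessible, and to which $u$ extends
holomorphically. Let $E$ be an invariant component. If a punctured transversal to
$E$ is accessible and $u$ extends holomorphically to its center, then, following
the plaques, all the regular points of $E$ are good. We then say that $E$ is
good. This holds as soon as $E$ contains a good point.

\textbf{Step 1 - Dicritical components and singular points other than saddles.}
The points of a dicritical component are good: integrate $\theta$ along the
plaques from $t=0$.

Let $p$ be a singular point with non-zero eigenvalues whose ratio is not real
negative. Choose a generator $Z$ of $\Theta$ whose eigenvalues have negative real
parts. Its real flow converges exponentially to $p$. Thus
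$u(q)=-\int_0^\infty\theta(Z)(\exp(rZ)q)\,dr$ is holomorphic near $p$, and $p$ is
good.

Let $p$ be a saddle-node, written in Dulac's form \cite{MR}
\[
Z=t^{k+1}\partial_t+\bigl(z(1+\mu t^k)+t^{k+1}R(t,z)\bigr)\partial_z .
\]
The function $w=-1/(kt^k)$ satisfies $Z(w)=1$. Starting from $(t_0,z_0)$ with
$t_0\neq0$, follow the real flow of $\zeta Z$, where $\zeta=e^{\pm3i\pi/4}$ and
the sign is that of $\operatorname{Im}w_0$. Then $|w_0+r\zeta|\geq C^{-1}(|w_0|+r)$
for $r\geq0$, and this persists for neighboring initial points with the same
$\zeta$. It follows that
\[
\int_0^\infty|t|^{k+1}dr\leq C|t_0|,\qquad
\frac{d|z|}{dr}\leq-\frac{|z|}{2}+C|t|^{k+1}.
\]
So the trajectory converges to $p$, its length is $O(|t_0|+|z_0|)$, and the
integral of $\theta$ along it converges locally uniformly. Hence $u$ is
holomorphic and bounded outside $D\cup\{t=0\}$, and $p$ is good.

\textbf{Step 2 - Returns.} Let $\Sigma$ be a transversal to an invariant
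component $E$, with coordinate $z$. A \emph{return} is a pair $(g,c)$, with
$g\in\operatorname{Diff}(\Sigma,0)$ and $c\in z\C\{z\}$, such that every small
$z\neq0$ is joined to $g(z)$ by a path $\gamma_z$ in its leaf, with
$\int_{\gamma_z}\theta=c(z)$, and $\pi\circ\gamma_z\to0$ uniformly when $z\to0$.
The returns form a group $\mathcal{R}_\Sigma$ under concatenation. The holonomy
of any loop of $E$ avoiding the singular points and the corners gives a return.
If $g=\mathrm{Id}$ then $c=0$, because the periods on loops vanish.

Suppose that some return satisfies $|g'(0)|\neq1$, say $|g'(0)|<1$. Concatenating
the paths $\gamma_{g^n(z)}$ shows that $z$ is accessible and that
\begin{equation}\label{eq:sum}
u(z)=-\sum_{n\geq0}c(g^n(z)).
\end{equation}
So $E$ is good.

Suppose now that $g(z)=z+\alpha z^{m+1}+\cdots$ with $\alpha\neq0$. By the
Leau--Fatou theorem, a punctured neighborhood of $0$ is covered by finitely many
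sectors, on each of which the iterates of $g$, or those of $g^{-1}$, tend to $0$
along a fixed direction, with a modulus comparable to $(|z|^{-m}+n)^{-1/m}$. All
these points are accessible, and (\ref{eq:sum}) holds for $g$ or for $g^{-1}$.
The convergence of this series forces $c=O(z^{m+1})$. The convergence is then
locally uniform and $u=O(|z|)$. Again $E$ is good.

\textbf{Step 3 - Saddles.} Let $p$ be a saddle on $E$. Choose coordinates near
the closed unit bidisc such that $E=\{z=0\}$ and
\[
Z=t\partial_t-\rho(t,z)\,z\partial_z,\qquad\operatorname{Re}\rho>0,\qquad
\rho_0=\rho(0,0)>0.
\]
Consider a formal solution $v=\sum v_j(t)z^j$ of $Z(v)=\theta(Z)$ whose
coefficients are holomorphic for $0<|t|\leq1$. We claim that \emph{the $v_j$ are
holomorphic at $t=0$}. By induction, $tv_j'-j\rho(t,0)v_j$ is holomorphic. This
equation has a regular singularity, so $v_j$ is meromorphic. A pole of order
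$n\geq1$ is impossible because $n+j\rho_0\neq0$. If moreover $v$ converges near
the circle $|t|=1$ of $E$, it converges near the disc by the maximum principle.

If $E$ is good, the claim shows that $u$ extends holomorphically from a
neighborhood of $E\setminus\{p\}$ to $p$. The real flow of $Z$ takes any point
with $t\neq0$ to $|t|=1$ while $|z|$ decreases. So the points near $p$ outside
the axes are accessible, and $u$ agrees there with this extension. Hence $p$ is
good.

By Steps 1 and 3 and the connectedness of $D$, if one point of $D$ is good then
all of them are. In that case $u$ is holomorphic near $D$, and the proof is
complete.

\textbf{Step 4 - No point is good.} By Steps 1 and 2, all the components are
invariant, all the singular points are saddles, and $(g,c)\mapsto g'(0)$ embeds
each $\mathcal{R}_\Sigma$ in the unit circle. In particular $\F$ is elliptic and
$\mathcal{R}_\Sigma$ is abelian.

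Call \emph{solution} on $\Sigma$ a series $v\in z\C[[z]]$ such that
$v\circ g-v=c$ for every return. Solutions exist. If $\mathcal{R}_\Sigma$ is
finite, take minus the average of the $c$. If it is infinite, then for each $n$
there is a return $(g,c)$ for which $g^*-1$ is invertible on
$z\C[[z]]/(z^{n+1})$. The equation for this return has a unique solution modulo
$z^{n+1}$. It solves the equation for any other return $(g_1,c_1)$, because
commutativity gives $(g^*-1)c_1=(g_1^*-1)c$. These truncated solutions are
compatible by uniqueness.

Since loops give returns, a solution extends along the regular part of $E$ to a
single-valued, transversely formal primitive of $\theta$. It induces a solution
on every transversal to $E$. By the claim of Step 3 it extends to the singular
points. The dual graph of $D$ is a tree. So it is enough to prove that, at a
corner $p=E\cap E'$, any solution $v$ along $E$ has the same Taylor series as
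some solution along $E'$.

If $\rho_0$ is irrational, the equation $Z(v)=\theta(Z)$ has at most one formal
solution vanishing at $p$, so any solution along $E'$ will do.

Suppose that $\rho_0=m/n$ in lowest terms. The local holonomy has finite order,
so by \cite{MM} we can assume $\rho\equiv m/n$. The fibers of the first integral
$F=t^mz^n$ in the bidisc are connected annuli. The periods on their loops vanish,
so $\theta(Z)$ contains no power of $F$. Dividing its coefficients by the numbers
$i-jm/n$ gives a holomorphic primitive $v_0$ of $\theta$ on the bidisc. On
$\Sigma=\{t=1\}$ and $\Sigma'=\{z=1\}$, replace each $c$ by
$c-(v_0\circ g-v_0)$. The local holonomies become the returns $(h,0)$ and
$(h',0)$, where $h$ and $h'$ are rotations of orders $n$ and $m$. Thus
$v=v_0+\varphi(F)$ for a formal series $\varphi$.

A return $(\tilde g,\tilde c)$ on $\Sigma'$ commutes with $(h',0)$. Hence
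$\tilde g(t)^m=\Gamma(t^m)$ and $\tilde c(t)=K(t^m)$ for some convergent $\Gamma$
and $K$. Start from $\Sigma$, go to $\Sigma'$ in a fiber of $F$, follow this
return, and come back in a fiber of $F$. This shows that
$\bigl(\Gamma(z^n)^{1/n},K(z^n)\bigr)$ is a return on $\Sigma$. Since $v$ is a
solution, $\varphi\circ\Gamma-\varphi=K$. Therefore $v_0+\varphi(F)$ is a
solution on $\Sigma'$, as required.

We obtain a primitive of $\theta$ on the formal completion of $M$ along $D$. By
the theorem on formal functions, it comes from an element of $\C[[x,y]]$.
\end{proof}

\section{Classification by the periods.}

\subsection{Transport of a $1$-form.}

Let $\phi$ be an isoholonomic equivalence from $\F$ to $\G$. It admits
\emph{local models}: biholomorphisms $\phi_i$ from $U_i$ into $M'$ that preserve
the divisors and the foliations, such that $\phi_i=\phi$ if $U_i$ contains a
singular point, and such that $\phi_i(q)$ and $\phi(q)$ lie on the same plaque
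otherwise. Indeed, in flow boxes $\phi=(T(t,z),h(z))$ with $h$ holomorphic, and
we can take $(t,h(z))$.

Let $\lambda'$ be a holomorphic $1$-form, pulled back to $M'$. The integrals
along the plaques
\[
B_i(q)=\int_{\phi_i(q)}^{\phi(q)}\lambda'
\]
are continuous and vanish on $D$, and the $B_i-B_j$ are holomorphic. Hence there
are holomorphic functions $e_i$ on the $U_i$, vanishing on $D$, such that
\begin{equation}\label{eq:e}
e_i(q)-e_j(q)=B_i(q)-B_j(q)=\int_{\phi_i(q)}^{\phi_j(q)}\lambda' .
\end{equation}
The $B_i-e_i$ glue in a continuous function $B$ vanishing on $D$. Set
\[
\lambda_i=\phi_i^*\lambda'+de_i .
\]
For a short path $\gamma$ in a leaf of $U_i$, the difference
$\int_{\phi\circ\gamma}\lambda'-\int_\gamma\lambda_i$ is the variation of $B$
along $\gamma$. So the $\lambda_i$ define a leafwise form, and \emph{its period on
a cycle $\gamma$ is the period of $\lambda'$ on $\phi\circ\gamma$}.

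\medskip

Suppose now that $\phi$ is strict. We then choose the local models as follows. On
an invariant component we take $(T(t,0),h(z))$. On a dicritical one we take
$(c(z)t,h(z))$, where $c$ is the isomorphism of the normal bundles. At a corner
between the two we take $(c(z)T(t,0)/c(0),h(z))$. Thus $\phi_i=\phi$ on $D$, and
on the overlaps
\begin{equation}\label{eq:chi}
\chi_{ij}:=\phi_j^{-1}\circ\phi_i=(t+\varepsilon(t,z),z)
\qquad\text{with}\qquad\varepsilon\,\partial_t\in\Theta(-D).
\end{equation}
This means $\varepsilon=O(z)$ on an invariant component and $\varepsilon=O(t^2)$
on a dicritical one.

Let $\lambda$ and $\lambda'$ be Liouville forms, and let $\Omega=\pi^*d\lambda$.
The divisor of $\Omega$ is $\sum(A_E-1)E$, where the integers $A_E\geq2$ depend
only on the weighted dual graph of $D$. Since $\phi$ preserves this graph,
$d\lambda_i=\kappa_i\Omega$ for some units $\kappa_i$. In a flow box of an
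overlap, let $G$ be a common primitive of the $\lambda_i$ along the plaques, and
write
\[
\lambda_i=s_i\,dz+dG .
\]

\begin{lem}\label{lem:s}
We have $s_j\circ\chi_{ij}=s_i$. Moreover
$\lambda_i-\lambda_j=\iota_{\xi_{ij}}\Omega$ for some sections $\xi_{ij}$ of
$\Theta(-D)$.
\end{lem}

\begin{proof}
The function $G-e_j$ is a primitive of $\phi_j^*\lambda'$ along the plaques. So
(\ref{eq:e}) reads $(G-e_j)\circ\chi_{ij}=G-e_i$. Comparing the two sides of
$\phi_i^*\lambda'=\chi_{ij}^*\phi_j^*\lambda'$ gives the first formula. Both
$\partial_ts_j$ and the coefficient of $\Omega$ are the product of a unit with
$z^{A_E-1}$, or with $t^{A_E-1}$ in the dicritical case. By (\ref{eq:chi}),
$s_i-s_j=s_j(t+\varepsilon,z)-s_j(t,z)$ is the product of a unit with
$\varepsilon\,\partial_ts_j$. This gives the second formula.
\end{proof}

\subsection{Construction of the conjugacy.}

\begin{proof}[Proof of Theorem \ref{thm:main}]
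\textbf{Step 1 -} The leafwise form $\theta=(\lambda_i-\pi^*\lambda)$ has no
periods. By Proposition \ref{prop:exact}, $\theta(X)=X(\hat u)$ for a formal
series $\hat u$. Let $\mathfrak{m}$ be the maximal ideal of $\C\{x,y\}$. The
ideal $\mathfrak{m}^2(a,b)$ contains a power of $\mathfrak{m}$. So for a suitable
truncation $u$ of $\hat u$ we have $\theta(X)=X(u)+\eta(X)$, where $\eta$ is a
holomorphic $1$-form with coefficients in $\mathfrak{m}^2$. We replace $\lambda$
by $\lambda+du+\eta$, which is again a Liouville form. If $\F$ is not elliptic,
we take $u=\hat u$ and $\eta=0$, so that $d\lambda$ is unchanged.

Now the forms $\lambda_i-\pi^*\lambda$ vanish on the leaves. Hence
\[
\lambda_i-\pi^*\lambda=\iota_{\xi_i}\Omega
\]
for some meromorphic vector fields $\xi_i$, tangent to the foliation, with poles
only along $D$. By Lemma \ref{lem:s}, $\xi_i-\xi_j\in\Theta(-D)$. By Lemma
\ref{lem:ext}, the $\xi_i$ are sections of $\Theta$. They induce a global section
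$\xi$ of $\Theta|_D$.

Let $\dv$ be the divergence with respect to $\Omega$. The divergence of a section
of $\Theta$ is holomorphic, and that of a section of $\Theta(-D)$ vanishes on
$D$. So the $\dv\xi_i$ glue in a holomorphic function on $D$, which is constant.
On a component with $\val\geq3$ the degree of $\Theta$ is negative, so $\xi$
vanishes there. Therefore
\begin{equation}\label{eq:div}
\dv\xi_i=0\quad\text{on }D.
\end{equation}
In particular $\xi$ vanishes on each dicritical component $E$, since
$\dv(f\,t\partial_t)=A_Ef$ on $E$.

\textbf{Step 2 -} Given a local generator $Z$ of $\Theta$, denote by $(q,v)$ the
point $vZ(q)$ of the total space of this line bundle. The system
\[
\dot q=vZ(q),\qquad\dot v=-v^2\dv Z(q)
\]
does not depend on the choice of $Z$, because $\dv(fZ)=Z(f)+f\dv Z$. It defines a
holomorphic vector field on the total space, including above the singular points.
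Outside $D$, write $\pi^*\lambda=s\,dz+dG$, so that $\Omega=ds\wedge dz$, and take
$Z=\partial_s$. The trajectories are then the straight lines $s=s_0+rv$ in the
leaves.

If $\xi_i=fZ$, then (\ref{eq:div}) reads $Z(f)+f\dv Z=0$ on $D$. So the graph of
$\xi$ above $D$ is invariant under this vector field. The graph is compact, hence
the flow is defined up to time $1$ in a neighborhood of it. Let $\psi_i(q)\in M$
be the projection of the point reached at time $1$ from $\xi_i(q)$. The map
$\psi_i$ is holomorphic near $U_i\cap D$. It sends $D$ into $D$, and it moves
every other point inside its leaf. If $z$, $G$ and $s$ are continued along the
trajectory, then $\xi_i=(s_i-s)\partial_s$ gives
\begin{equation}\label{eq:psi}
z\circ\psi_i=z,\qquad s\circ\psi_i=s_i .
\end{equation}
In particular $\psi_i^*\Omega=ds_i\wedge dz=\phi_i^*d\lambda'$.

\textbf{Step 3 -} We claim that $\psi_i=\psi_j\circ\chi_{ij}$ near any point $p$
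of $D$ in an overlap. By (\ref{eq:psi}) and Lemma \ref{lem:s}, the functions $z$
and $s$ have the same pull-backs by these two maps.

Suppose that $p$ is on an invariant component $E$. Both maps send $p$ to the same
point $p_1$, along the same trajectory of $\xi|_E$. This trajectory avoids the
singular points and the corners, since they are zeros of $\xi|_E$ as a vector
field. Near $p_1$, the function $\partial_ts$ is $z^{A_E-1}$ times a unit. So $s$
is injective on the plaques $z\neq0$ of a small flow box, and the two maps agree.

Suppose that $p$ is on a dicritical component $E$. Since $\xi|_E=0$, both maps
are of the form $(t+O(t^2),z)$. As $s(t,z)-s(0,z)$ is $t^{A_E}$ times a unit, they
agree again.

Thus the maps $\psi_i\circ\phi_i^{-1}$ glue in a holomorphic map
$(M',D')\to(M,D)$. It descends to a germ $\Psi:(\C^2,0)\to(\C^2,0)$ with
$\Psi^*d\lambda=d\lambda'$. Hence $\Psi$ is a biholomorphism. It sends $\G$ to
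$\F$, and $\Psi\circ\phi$ moves each point inside its leaf. The required
biholomorphism is $\Psi^{-1}$.
\end{proof}

\subsection{The set of periods.}

Fix $\F$ and a Liouville form $\lambda$. Let $V$ be the vector space of the
leafwise forms that have a representative $(\theta_i)$, on some covering, with
\[
d\theta_i\in\OO(-D)\,\Omega,\qquad
\theta_i-\theta_j=\iota_{\xi_{ij}}\Omega,\quad\xi_{ij}\in\Theta(-D).
\]

\begin{thm}\label{thm:real}
The periods of the Liouville forms on the foliations strictly equivalent to $\F$,
read on the cycles of $\F$, are exactly the periods of the leafwise forms
$k(\pi^*\lambda+\theta)$ with $k\in\C^*$ and $\theta\in V$.
\end{thm}

\begin{proof}
Let $\phi$ be strict and let $\lambda'$ be a Liouville form. By (\ref{eq:chi}),
the units $\kappa_i$ agree on $D$, so they have a constant value $k$ there. By
Lemma \ref{lem:s}, $(k^{-1}\lambda_i-\pi^*\lambda)$ belongs to $V$.

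Conversely, let $\theta\in V$ and $\lambda_i=\pi^*\lambda+\theta_i$. On the
overlaps write $\lambda_i=s_i\,dz+dG$. The equation $s_j\circ\chi_{ij}=s_i$ has a
unique solution of the form (\ref{eq:chi}). This follows from the implicit
function theorem, after dividing by $z^{A_E-1}$, or after setting
$\varepsilon=t\varepsilon_1$ and dividing by $t^{A_E}$. The solution does not
depend on the flow box or on $G$, and by uniqueness the $\chi_{ij}$ form a
cocycle. Gluing the $U_i$ by these maps gives a foliated surface $M'$ that
contains $D$ with the same self-intersections. By \cite{Gr} it contracts to
$(\C^2,0)$, and it is the reduction of a foliation $\G$. Patch the inclusions
$\phi_i:U_i\to M'$ along the plaques with a partition of unity. The result is the
identity on $D$ and has an invertible differential along $D$. So it is a strict
equivalence with local models $\phi_i$.

We have $\chi_{ij}^*\lambda_j=\lambda_i+d(G\circ\chi_{ij}-G)$. The functions
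$G\circ\chi_{ij}-G$ form a cocycle on $M'$ that vanishes on $D$. Write it as
$f_i-f_j\circ\chi_{ij}$, with $f_i$ vanishing on $D$. The forms $\lambda_i+df_i$
glue in a $1$-form $\lambda'$. It descends to a Liouville form, because
$d\lambda'$ has the same divisor as $\Omega$. Finally $e_i=-f_i$ satisfies
(\ref{eq:e}), so the transport of $\lambda'$ is $(\lambda_i)$.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:real} together classify, in the strict class
of a degenerate non-elliptic foliation, the pairs made of a foliation and an area
form. In the elliptic case the periods still determine the foliation.

\section{Unfoldings.}

We use the theorem of Mattei \cite{Ma} in the following form. The universal
equisingular unfolding of $\F$ has a simultaneous reduction
$\Pi:\mathbb{M}\to(\C^2\times\C^\delta,0)$, with fibers $M_\tau$ and $M_0=M$. It
is locally a product along $D$. That is, there are biholomorphisms
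$\phi_{i,\tau}$ from $U_i$ into $M_\tau$, holomorphic in $\tau$, with
$\phi_{i,0}=\mathrm{Id}$, that preserve the divisors and the foliations, and such
that the $\phi_{j,\tau}^{-1}\circ\phi_{i,\tau}$ preserve each plaque. For
$w\in\C^\delta$, let $v_i=\partial_w\phi_{i,\tau}|_{\tau=0}$, a vector field of
$\mathbb{M}$ along $U_i$. The $v_i-v_j$ form a cocycle of $\Theta$, and its class
defines an isomorphism $\C^\delta\to H^1(D,\Theta)$, the Kodaira--Spencer map.

Patching the $\phi_{i,\tau}$ along the plaques gives isoholonomic equivalences
$\phi_\tau$ with these local models. We use them to identify the cycles of
$\F_\tau$ with those of $\F$.

\begin{proof}[Proof of Theorem \ref{thm:unf}]
\textbf{Step 1 -} Let $\Lambda=\Pi^*(x\,dy)$. We transport it by $\phi_\tau$. The
right-hand side of (\ref{eq:e}) is holomorphic in $(q,\tau)$ and vanishes for
$\tau=0$. The group $H^1(D\times\{0\},\OO_{M\times\C^\delta})$ is zero. So we can
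choose the $e_{i,\tau}$ holomorphic in $\tau$, with $e_{i,0}=0$. The leafwise form
\[
\theta_\tau=\bigl(\phi_{i,\tau}^*\Lambda+de_{i,\tau}\bigr)
\]
has the periods of $x\,dy$ on $\F_\tau$. Define $P(\tau)$ as the class of
$\theta_\tau(X)$ modulo $(a,b)$. It is holomorphic in $\tau$.

By Proposition \ref{prop:exact}, two leafwise forms with the same periods take
values on $X$ that differ by some $X(\hat u)$, hence by an element of $(a,b)$. So
$P(\tau)$ depends only on the periods. It vanishes if they are those of a
holomorphic form $\eta$, because $\eta(X)\in(a,b)$.

\textbf{Step 2 -} Let us differentiate at $\tau=0$ in a direction $w$. Relation
(\ref{eq:e}) gives $\partial_w(e_i-e_j)=\Lambda(v_j)-\Lambda(v_i)$. Thus the
$\partial_we_i+\Lambda(v_i)$ glue in a function $u\in\C\{x,y\}$. Set
$\zeta_i=v_i(x)\partial_x+v_i(y)\partial_y$. By Cartan's formula,
\[
\partial_w\theta_\tau(X)=(dx\wedge dy)(\zeta_i,X)+X(u).
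\]
Suppose that $dP_0(w)=0$. Then the function $(dx\wedge dy)(\zeta_i,X)$ belongs to
$(a,b)$. So it equals $(dx\wedge dy)(\zeta,X)$ for a holomorphic vector field
$\zeta$ on $(\C^2,0)$. The $\xi_i=\zeta_i-\zeta$ are meromorphic vector fields on
the $U_i$, tangent to the foliation, with poles only along $D$, and
$\xi_i-\xi_j=v_i-v_j$. By Lemma \ref{lem:ext} they are sections of $\Theta$. The
Kodaira--Spencer class of $w$ is therefore zero, and $w=0$. Hence $dP_0$ is
injective.
\end{proof}

\section{Two examples.}

\subsection{The foliations of cusp type.}

Consider the unfolding of \cite{Ge} given by
\[
f_\alpha=\frac{y^2+x^3+\alpha x^2y}{xy}.
\]
The leaf $f_\alpha=c$ is parametrized by $x=t(c-t)/(1+\alpha t)$ and $y=tx$. The
segment from $t=0$ to $t=c$ is a vanishing asymptotic cycle $\gamma_c$, and
\[
\int_{\gamma_c}x\,dy-y\,dx=\int_0^c\frac{t^2(c-t)^2}{(1+\alpha t)^2}\,dt
=\frac{c^5}{30}\bigl(1-\alpha c+O(c^2)\bigr).
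\]
Another Liouville form changes this period by a constant factor and by terms in
$O(c^7)$. So the modulus of Mattei $\alpha$ is, up to sign, the ratio of the
first two coefficients of the period of any Liouville form.

\subsection{Moving the singular points.}

When the cross-ratios are allowed to move, the period map contains Schwarz's
hypergeometric maps, which need not be injective. For $\tau\neq0,1$, let $\F_\tau$
be the foliation with first integral
\[
f_\tau=x^4\,y\,(y-x)^3\,(y-\tau x)^2 .
\]

\begin{prop}\label{prop:four}
There are $\tau\neq\tau'$, an isoholonomic equivalence from $\F_\tau$ to
$\F_{\tau'}$, and two Liouville forms with the same periods, although $\F_\tau$
and $\F_{\tau'}$ are not analytically equivalent.
\end{prop}

\begin{proof}
The family is an equisingular unfolding. So any path of parameters gives an
isoholonomic equivalence that preserves the first integral. Let
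$\lambda=x\,dy-y\,dx$ and $t=y/x$. Outside the four lines,
\[
\lambda=f_\tau^{1/5}\,\varpi,\qquad
\varpi=t^{-1/5}(t-1)^{-3/5}(t-\tau)^{-2/5}\,dt .
\]
The asymptotic cycles lie in the four lines, on which $\lambda$ vanishes. The
twisted homology of the sphere minus four points has dimension two \cite{DM}. For
small $\tau$ consider
\[
I_1(\tau)=\int_0^\tau\varpi,\qquad I_2(\tau)=\int_1^\infty\varpi .
\]
The functions $\tau^{-2/5}I_1$ and $I_2$ are holomorphic and non-zero at $\tau=0$,
so these two twisted cycles form a basis. Hence the period of $\lambda$ on any
loop, followed along a path of parameters, is a constant linear combination of
$I_1$ and $I_2$.

Write $I_1/I_2=\sigma^{2/5}$, where $\sigma$ is a local coordinate at $\tau=0$.
Let the argument of $\sigma$ increase by $5\pi$. We go from $\tau$ to the point
$\tau'\neq\tau$ with coordinate $-\sigma$, and $I_1/I_2$ comes back to its initial
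value. So $I_1$ and $I_2$ are multiplied by the same constant $k\neq0$, and the
periods of $\lambda$ on $\F_{\tau'}$ are those of $k\lambda$ on $\F_\tau$. The four
separatrices have distinct Camacho--Sad indices. An analytic equivalence would
therefore preserve each of them, hence their cross-ratio, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} M. Berthier and D. Cerveau, \emph{Quelques calculs de cohomologie
relative}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

\bibitem{BL} M. Berthier and F. Loray, \emph{Cohomologie relative des formes
r\'esonnantes non d\'eg\'en\'er\'ees}, Asymptot. Anal. 15 (1997).

\bibitem{Br} M. Brunella, \emph{Birational geometry of foliations}, IMPA
Monographs 1, Springer, 2015.

\bibitem{CG} G. Calsamiglia and Y. Genzmer, \emph{Classification and moduli
spaces of dicritical singularities}, arXiv:1406.6498.

\bibitem{CS} C. Camacho and P. Sad, \emph{Invariant varieties through
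singularities of holomorphic vector fields}, Ann. of Math. 115 (1982), 579--595.

\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric
functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem{GB} D. Garba Belko, \emph{Cohomologie relative de formes non
exceptionnelles}, Ann. Fac. Sci. Toulouse 8 (1999), 203--218.

\bibitem{Ge} Y. Genzmer, \emph{Classification of absolutely dicritical foliations
of cusp type}, arXiv:1203.1598.

\bibitem{Gr} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle
analytische Mengen}, Math. Ann. 146 (1962).

\bibitem{LS} V. Le\'on and B. Sc\'ardua, \emph{Relative cohomology and
deformations of logarithmic foliations on complex spaces}, arXiv:2608.06302.

\bibitem{Li} \emph{Liouvillian integrability of complex cusp foliations},
preprint, arXiv:2612.36898.

\bibitem{MMS} D. Mar\'{\i}n, J.-F. Mattei and \'E. Salem, \emph{Topological
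moduli space for germs of holomorphic foliations II: universal deformations},
arXiv:2105.12688.

\bibitem{MR} J. Martinet and J.-P. Ramis, \emph{Probl\`emes de modules pour des
\'equations diff\'erentielles non lin\'eaires du premier ordre}, Publ. Math.
IH\'ES 55 (1982).

\bibitem{Ma} J.-F. Mattei, \emph{Modules de feuilletages holomorphes singuliers
I: \'equisingularit\'e}, Invent. Math. 103 (1991), 297--325.

\bibitem{MM} J.-F. Mattei and R. Moussu, \emph{Holonomie et int\'egrales
premi\`eres}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 469--523.

\bibitem{ORV} L. Ortiz-Bobadilla, E. Rosales-Gonz\'alez and S. M. Voronin,
\emph{Thom's problem for degenerated singular points of holomorphic foliations in
the plane}, Mosc. Math. J. 12 (2012).

\bibitem{P1} E. Paul, \emph{Cycles \'evanescents d'une fonction de Liouville de
type $f_1^{\lambda_1}\cdots f_p^{\lambda_p}$}, Ann. Inst. Fourier 45 (1995),
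31--63.

\bibitem{P2} E. Paul, \emph{Feuilletages holomorphes singuliers \`a holonomie
r\'esoluble}, J. Reine Angew. Math. 514 (1999).

\bibitem{Sa} M. Saito, \emph{Period mapping via Brieskorn modules}, Bull. Soc.
Math. France 119 (1991).

\bibitem{T1} L. Teyssier, \emph{\'Equation homologique et cycles asymptotiques
d'une singularit\'e n\oe ud-col}, Bull. Sci. Math. 128 (2004).

\bibitem{T2} L. Teyssier, \emph{Analytic normal forms for planar resonant saddle
vector fields}, arXiv:2212.04300.

\bibitem{Tr} Truong Hong Minh, \emph{Sliding invariants and classification of
singular holomorphic foliations in the plane}, arXiv:1304.4805.

\bibitem{We} A. Weinstein, \emph{Symplectic manifolds and their Lagrangian
submanifolds}, Adv. Math. 6 (1971).

\end{thebibliography}

\end{document}
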